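\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Fl}{Fl}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}\newcommand{\OO}{\mathcal O}
\newcommand{\g}{\mathfrak g}\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}\newcommand{\q}{\mathfrak q}
\newcommand{\rb}{\bar\rho}\newcommand{\cb}{\bar\chi}\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal A}\newcommand{\cN}{\mathcal N}\newcommand{\cS}{\mathcal S}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
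\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{intro}{Theorem}
\newtheorem*{introconj}{Conjecture}
\newtheorem*{introcor}{Corollary}

\title{Serre's conjecture over $\F_9$ for sextic fields of negative discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}

A sextic extension of a totally real field, with Galois group $S_6$ and totally negative discriminant, determines a representation with projective image $\PSL_2(\F_9)$ over its CM discriminant field. Under conditions at $3$ and $\infty$, and provided that this field contains no primitive third or fifth root of unity, we show that the representation occurs in the mod $3$ cohomology of $\GL_2$. Imaginary quadratic fields are included. We find an abelian surface over a solvable extension, and then descend modulo $3$ using the Shimura variety of $U(2,2)$.

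\section*{Introduction}

Over a CM field, Serre's conjecture takes the following form.

\begin{introconj}
Let $K$ be a CM field. Every continuous irreducible $\rb:G_K\to\GL_2(\bar\F_p)$ is \emph{modular}: it is attached to a Hecke eigenclass in the $\bar\F_p$-cohomology of a locally symmetric space for $\GL_2/K$.
\end{introconj}

Ellenberg \cite{Ell} proved the original conjecture for odd representations $G_\Q\to\GL_2(\F_9)$, with restrictions at $3$ and $5$. Khare and Wintenberger \cite{KW} then settled the conjecture over $\Q$, and Allen, Khare and Thorne \cite{AKT1} treated projective image $\PSL_2(\F_9)$ over all totally real fields. Over CM fields there are results for $\F_2$, $\F_3$ and $\F_5$ \cite{AKT2,CN}. These realize $\rb$ on an elliptic curve, using a modular curve of genus zero. For $\F_9$ the corresponding moduli space is a surface of general type, and no method is known for lifting $\rb$ to a geometric representation of $G_K$. We prove the following.

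\begin{intro}
Let $K$ be a CM field with maximal real subfield $F$. Suppose that $\zeta_3,\zeta_5\notin K$, and that every prime of $F$ above $3$ splits in $K$. Let
\[\rb:G_K\to\GL_2(\bar\F_3)\]
have projective image $\PSL_2(\F_9)$, and suppose that
\begin{itemize}
\item the field cut out by the projective representation is Galois over $F$ with group $S_6$, and its complex conjugations lie in a single conjugacy class;
\item $\rb$ is reducible on the decomposition group of every prime above $3$.
\end{itemize}
Then $\rb$ is modular.
\end{intro}

There is no condition on $\rb$ at $5$, and none on its diagonal characters at $3$. The simplest case is this.

\begin{introcor}
Let $N/\Q$ be a sextic field with Galois group $S_6$, whose discriminant $\Delta$ is negative and congruent to $1$ modulo $3$. Then the normal closure of $N$ is cut out by the projective representation of a mod $3$ Bianchi eigenclass over $\Q(\sqrt\Delta)$.
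\end{introcor}

Recall that $\PSL_2(\F_9)\cong A_6$, and that $S_6$ has three classes of involutions. The results of \cite{Ell,AKT1} concern sextic fields on which complex conjugation is a double transposition. The theorem concerns the other two classes.

The geometry is Ellenberg's, and the use of solvable points goes back to Taylor \cite{Tay03}. Lines on a quadric give points of degree four on a Hilbert modular surface. The surface has an action of all of $S_6$, so its twist descends to $F$, and the points can be found over a solvable CM extension $L$. This makes $\rb|G_L$ modular.

At this stage \cite{Ell} lifts $\rb$ to characteristic zero and applies cyclic descent. We instead lift a twist of $\rb$ plus its conjugate dual, and descend that to a cusp form on $U(2,2)$. If $\rb$ were not modular, the boundary would not contribute to the relevant cohomology, and patching would give a maximal Cohen--Macaulay module. Along the reducible locus the patched deformation space is a cone over a product of two projective spaces. The Galois action then produces more Cohen--Macaulay twists of one sheaf than this cone can carry. When $F=\Q$, one further twist is needed, and it comes from the representation theory of $\GL_2(\Q_p)$.

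Several ideas are borrowed. The passage from $\GL_2$ to $U(2,2)$ is that of \cite{Sch,ACC}. Dotto and Thorne \cite{DT} also patch at a reducible representation without killing the whole dual Selmer group. Our graded rings are a form of the generalized matrix algebras of \cite{BC}, and our lifts are constructed as in \cite{KW}. The semisimplicity argument in Lemma~\ref{galois} is Nekov\'a\v r's \cite{Nek}. Lemma~\ref{koszul} is a version of a familiar property of modules of covariants for a torus \cite{Sta}. Like \cite{Sch}, we use the endoscopic classification for quasi-split unitary groups \cite{Mok}.

We do not prove the conjecture for all representations over $\F_9$. Without the $S_6$ symmetry, our points of degree four need not lie in a CM field. We also leave open the case where $\rb$ is locally irreducible at $3$, and we do not optimize the level.

\section*{Notation}

We write $D_v$ for a decomposition group, $c$ for complex conjugation, and $\eps$ for the $p$-adic cyclotomic character. Galois representations, weights and ordinary parts are normalized as in \cite{ACC}. For a level $U$, the locally symmetric space of $\GL_2$ over the CM field in question is $X_U$. Modularity is preserved by twisting, by duality and by conjugation by $c$.

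A \emph{solvable} extension is a tower of cyclic extensions. A totally real field has solvable totally real Galois extensions with prescribed Galois completions at any finite set of finite places \cite[Lemma 4.1.2]{CHT}.

Let $\tilde K$ be the normal closure of $K$ over $\Q$. Suppose that $p$ is odd and that $\rb(G_{\tilde K})$ contains a conjugate of $\SL_2(\F_q)$, where $q\ge5$ is a power of $p$. This property survives solvable extensions. By Goursat's lemma, some element of the commutator subgroup of $G_{\tilde K}$ has eigenvalue ratio $-1$ under every $G_\Q$-conjugate of $\rb$. Hence $\rb$ is \emph{decomposed generic}: there is a prime $\ell\ne p$, totally split in $K$, above which $\rb$ is unramified and no ratio of two Frobenius eigenvalues is $\ell$. If $q\geq7$ we call $\rb$ \emph{big}. We always take $q$ maximal.

\section{Realization on an abelian surface}

In this section and the next, $K$ and $\rb$ are as in the theorem.

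\begin{prop}\label{hbav}
There are a solvable CM extension $L/K$ with $\zeta_3,\zeta_5\notin L$, and a principally polarized abelian surface $A/L$ with real multiplication by $\Z[(1+\sqrt5)/2]$, such that
\begin{itemize}
\item $A$ has potentially multiplicative reduction above $3$ and $5$;
\item the image of $G_{\tilde L}$ on $A[\sqrt5]$ contains $\SL_2(\F_5)$;
\item $\rb|G_L$ is a twist of $A[3]\otimes_{\F_9}\bar\F_3$, for one of the two embeddings of $\F_9$.
\end{itemize}
\end{prop}

\begin{cor}\label{overL}
There is a solvable CM extension $L/K$ with $\zeta_3\notin L$ such that $\rb|G_L$ is the residual representation of a cuspidal representation $\pi$ of $\GL_2/L$ which has weight zero and is ordinary at $3$.
\end{cor}

\begin{proof}
We use two results. First, over a CM field not containing $\zeta_5$, a decomposed generic representation in $\GL_2(\F_5)$ with cyclotomic determinant becomes the $5$-torsion of a modular elliptic curve over a solvable CM extension. The curve may be taken multiplicative above $5$. The extension may be taken disjoint from any given finite extension \cite{AKT2}, \cite[\S6.1]{CN}.

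Second, we use \cite[Theorem 5.2]{CN}. A finitely ramified lift of the dual of this $5$-torsion, with determinant $\eps^{-1}$, is automorphic if it is potentially semistable but not potentially crystalline above $5$, with Hodge--Tate weights $0,1$. Here the residual representation must be decomposed generic and absolutely irreducible over the field of fifth roots of unity, and its projective field must not contain $\zeta_5$.

These apply to $A[\sqrt5]$ and the dual of $T_{\sqrt5}A$; the maximal abelian subextension of the projective field is $L(\sqrt5)$, which does not contain $\zeta_5$. So, after enlarging $L$, the surface $A$ corresponds to a cuspidal $\pi$ of weight zero. Above $3$, local-global compatibility up to semisimplification \cite{Var} and genericity make $\pi$ a twist of the Steinberg representation. It is therefore ordinary. Finally, twist $\pi$ by a character of finite order.
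\end{proof}

\section{Proof of Proposition \ref{hbav}}

Let $\cS\subset\mathbb P^5$ be the surface on which the elementary symmetric functions $\sigma_1,\sigma_2,\sigma_4$ vanish. By work of Hirzebruch and van der Geer \cite[VIII.2]{vdG}, the cusp forms of weight two identify $\cS$ with the Hilbert modular surface of full level $3$ for $\Q(\sqrt5)$, with its ten cusps resolved. The group $\PSL_2(\F_9)$ acts as $A_6$.

The $S_6$-extension of $F$ has quadratic subfield $K$, so complex conjugations are odd permutations. Applying an outer automorphism of $S_6$ if necessary, we may assume that they are triple transpositions. Let $N/F$ be the resulting totally complex sextic field. The corresponding twist of $\cS$ is
\[\cS_N:\qquad \Tr\theta=\Tr\theta^2=\Tr\theta^4=0\qquad(\theta\in\mathbb P(N)).\]

Let $K_1\supset K$, and suppose that $G_{K_1}\to A_6=\PSL_2(\F_9)$ lifts to $\rb':G_{K_1}\to\GL_2(\F_9)$ with cyclotomic determinant. Then the non-cuspidal part of $\cS_N$ over $K_1$ is the fine moduli space of surfaces $A$ with a symplectic isomorphism $A[3]\cong\rb'$. Indeed, both are forms of the same variety inducing the same Galois action on $A_6$. The centralizer of $A_6$ among its automorphisms is trivial, since $A_6$ acts irreducibly on the cusp forms. Moreover $\rb|G_{K_1}$ is a twist of $\rb'$ or of its Frobenius conjugate, because $\mathrm{Aut}(A_6)=\mathrm{P\Gamma L}_2(\F_9)$.

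As in \cite{Ell}, we intersect $\cS_N$ with lines on the quadric $\Tr\theta=\Tr\theta^2=0$. For the algebra $(k[y]/(y^3-1))^2$, write
\[\theta=(u+x_0y+x_1y^2,\ -u+x_2y+x_3y^2).\]
The equations become
\[u^2+x_0x_1+x_2x_3=0,\qquad u(x_0^3+x_1^3-x_2^3-x_3^3)-u^4-3x_0x_1x_2x_3=0.\]
The quadric contains Ellenberg's lines
\[\ell_{\alpha,\beta,\gamma}:\qquad x_0=\alpha x_2+\beta u,\quad x_3=-\alpha x_1+\gamma u,\quad u=-\beta x_1-\gamma x_2,\]
and $\ell_{0,0,0}$ is a component of the resolution of a cusp.

\subsection{Real places}

For the real algebra $\C^3$ we can use these coordinates over $\C$, with real structure $\bar u=-u$, $x_2=\bar x_1$, $x_3=\bar x_0$. For real $\delta$ the line $\ell_{0,i\delta,i\delta}$ is real. Put $x_1=e^{i\phi}$. As $\delta\to0$, the quartic divided by $\delta$ tends to $4\cos\phi\sin3\phi$, which has four simple zeros modulo $\pi$. So some real line meets $\cS_N$ in four distinct real points.

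\subsection{Finite places}\label{finite}

Let $k$ be a nonarchimedean local field with $N\otimes_F k\cong(k[y]/(y^3-1))^2$. Take $\beta=-\gamma=3\alpha^2\delta^2$. As $\alpha\to0$, the quartic divided by $3\alpha^2$ tends to
\[x_1^2x_2^2-\delta^2(x_1-x_2)(x_1^3-x_2^3).\]
For small $\delta\neq0$, Hensel's lemma gives four distinct roots $x_1/x_2$ in $k$, asymptotic to $\pm\delta^{\pm1}$. So there are $k$-lines meeting $\cS_N$ in four distinct $k$-points, as close as we like to $\ell_{0,0,0}$. Non-cuspidal points close enough to a cusp have potentially multiplicative reduction.

\subsection{A global line}

Choose a place $v_0\nmid15$ of $F$, split in $K$, whose Frobenius is a double transposition and moves both $\zeta_3$ and $\zeta_5$. This is possible because $A_6$ is perfect. Then \S\ref{finite} applies to $F_{v_0}$.

The lines on the quadric form a Severi--Brauer threefold over $F$, with points at all real places. The obstruction to the existence of $\rb'$ is a Brauer class of $K$. We may assume that both classes are trivial above $v_0$. Choose a solvable totally real $F_1/F$, split at $v_0$, such that $F_1$ kills the first class and $K_1=KF_1$ kills the second. Arrange also that the completions of $F_1$ above $3$ and $5$ contain $\zeta_3$ and split $N$. The variety of lines is now $\mathbb P^3_{F_1}$.

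Let $I$ be the variety of pairs consisting of a line and a non-cuspidal point of $\cS_N$ on it. It is a conic bundle over an open subset of $\cS_N$, and has degree four over $\mathbb P^3$. Let $K_2$ be the normal closure of $K_1(\zeta_5)$. Over $K_2$, symplectic bases of $A[\sqrt5]$ form an $\SL_2(\F_5)$-cover $I'\to I$. It is geometrically irreducible, by strong approximation for $\SL_2$.

By Hilbert irreducibility with weak approximation \cite{Eke}, there is a line over $F_1$ whose fibre in $I'$ is the spectrum of a field of the generic degree, and which is close to the lines found above at all places over $3$, $5$, $v_0$ and $\infty$. Let $F_2/F_1$ be the splitting field of its four points on $\cS_N$. It is solvable, totally real and split above $v_0$. Hence $L=KF_2$ is a CM field containing neither $\zeta_3$ nor $\zeta_5$.

Any of the four points gives $A/L$. Since $\tilde L$ lies in a solvable Galois extension of $K_2$ and $\SL_2(\F_5)$ is perfect, $A[\sqrt5]$ has the required image. \qed

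\section{Deformations of a reducible representation}\label{def}

Let $p$ be odd. Let $K$ be a CM field with $\zeta_p\notin K$, such that each place $v\mid p$ of its real subfield $F$ splits as $\tilde v\tilde v^c$. Put $d=[F:\Q]$. Let $\rb:G_K\to\GL_2(k)$ be big, and reducible at each place above $p$. Here $k=\OO/\varpi$ for a sufficiently large $p$-adic integer ring $\OO$.

Let $S$ be a finite set of finite places of $F$, strictly containing the set $S_p$ of places above $p$, outside which $K/F$ and $\rb$ are unramified. Let $\cb:G_{F,S}\to k^\times$ have prime order $m\nmid p(p-1)|\rb(G_K)|$, and assume that it is nontrivial on $D_v$ for every $v\in S$. Put
\[V_+=\rb\otimes\cb,\qquad V_-=V_+^{c\vee}\otimes\eps^{-3},\qquad \bar V=V_+\oplus V_-.\]

The symmetric hyperbolic pairing extends $\bar V$ to $\bar r:G_F\to\mathcal G_4(k)$ with multiplier $\eps^{-3}$, where $\mathcal G_4$ is the group of \cite{CHT}. Its adjoint is $\g=\g_{-1}\oplus\g_0\oplus\g_1$, with $\g_{\pm1}=\Hom(V_\mp,V_\pm)$ and $\g_0=\mathrm{Ind}_K^F\ad\rb$. Each complex conjugation fixes a copy of $\mathfrak{so}_4$. So its $-1$ eigenspaces on the three summands have dimensions $3,4,3$.

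Let $G'$ be a sufficiently deep term of the derived series of $G_K$. Its image under $(\rb,\rb^c)$ is $\SL_2(\F_q)^2$ or the graph of an automorphism. Thus each of $\g_{\pm1}$ is either absolutely simple under $G'$, or a sum of absolutely simple modules of dimensions $1$ and $3$.

There is an element $z\in G_K$ killed by $\rb$, $\rb^c$ and $\eps$, with $\cb(z)\ne1$. There is also such an element $z_v$ in $D_v\cap G_K$ for each $v\in S$. Consequently subquotients of $\g_{\pm1}$ have no local $H^0$ or $H^2$ at $v\in S$, and no local $H^1$ if $v\nmid p$.

\subsection{The rings}

For $v\mid p$, let $V_+|D_{\tilde v}$ have subcharacter $\alpha_1$ and quotient $\alpha_2$. Define $\beta_1,\beta_2$ likewise for $V_-$. We consider lifts $V$ with extra data of one of two types.
\begin{itemize}
\item \emph{Type B.} The data are characters $\chi_1,\dots,\chi_4$ of $D_{\tilde v}$ lifting $\alpha_1,\beta_1,\beta_2,\alpha_2$, with $\chi_i\eps^{i-1}$ trivial on $\mathrm{Art}(\mu_{p^\infty}(F_v))$. A \emph{flag} is a stable full flag with these graded characters. Put $e=d$.
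\item \emph{Type P}, used only when $F=\Q$. The data are two-dimensional pseudocharacters $T_1,T_2$ lifting $\alpha_1+\beta_1$ and $\beta_2+\alpha_2$. A \emph{flag} is a stable plane with trace $T_1$, whose quotient has trace $T_2$. Put $e=2$.
\end{itemize}
Flags form a projective scheme over the universal ring of local lifts with data. Its scheme-theoretic image is our local condition at $v$. We impose no condition at other places.

Choose a basis adapted to $V_+\oplus V_-$ and elements $g_0,g_1\in G_K$ such that $\bar V(g_0)$ is diagonal with distinct entries, and the $(1,2)$ and $(3,4)$ entries of $\bar V(g_1)$ are nonzero. Call a lift of $\bar r$ with multiplier $\eps^{-3}$ \emph{normalized} if $V(g_0)$ is diagonal, and if these two entries and one chosen unit entry of the pairing are Teichm\"uller lifts. Every lift is conjugate to a normalized one, uniquely up to $\mathbb G_m=\{\mathrm{diag}(s,s,s^{-1},s^{-1})\}$.

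For a finite set $Q$ of further places, let $R_Q$ classify normalized lifts with data, unramified outside $S\cup Q$ and satisfying the local conditions. The action of $\mathbb G_m$ gives a grading $R_Q=\prod_jR_{Q,j}$. The diagonal blocks of $V$ have weight $0$, and the other two blocks have weights $\pm1$.

The pairing is determined by $V$, since a self-adjoint automorphism of $V$ is scalar. So the entries of the off-diagonal blocks generate $R_{Q,\pm1}$ over $R_{Q,0}$. The algebra spanned by $V(G_K)$ over the ring of traces contains the matrix units of the diagonal blocks. So $R_{Q,0}$ is topologically generated by traces and by the values of the data at $p$.

A representation over $\bar\Q_p$ with residual semisimplification $\bar V$, a symmetric pairing and flags as above, unramified outside $S\cup Q$, gives a point of $R_{Q,0}$. Indeed, after normalizing, the diagonal blocks are integral and products of opposite off-diagonal entries have positive valuation. One then rescales by $\mathbb G_m$.

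For $v\in S$ let $R_v$ classify local lifts for which $V(z_v)$ is block diagonal. By Hensel's lemma, adding to $R_Q$ a framing of this kind at each $v\in S$ adds $8|S|-1$ free variables of weight zero. Call the result $R_Q^\square$.

For $v\nmid p$ the ring $R_v$ has weight zero. It is a completed tensor product of two lifting rings for $\GL_2$ if $v$ splits, and is one such ring with four extra variables otherwise. Hence $R^p=\hat\bigotimes_{v\in S\setminus S_p}R_v$ is reduced, $\OO$-flat and equidimensional of dimension $1+8|S\setminus S_p|$ \cite[Theorem 2.5]{Sho}.

\subsection{Auxiliary primes}

A \emph{Taylor--Wiles place of level $N$} is a place $w$ of $F$ of degree one, split in $K$, with norm $1$ modulo $p^N$, at which $\bar V$ has four distinct Frobenius eigenvalues. We always choose such places with distinct residue characteristics, avoiding any finite set of primes already in use.

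Write $H_c^i$ for the cohomology of $G_{F,S\cup Q}$ with compact support at $S$. The modules $\g_{\pm1}$ have no local cohomology at Taylor--Wiles places. So
\[H^1_\pm=H^1(\g_{\pm1})\qquad\text{and}\qquad H^2_\pm=H^2_c(\g_{\pm1})\]
do not depend on $Q$. These places cannot remove the obstructions in $H^2_\pm$, but they can make them generic.

\begin{lem}\label{TW}
There is an integer $n$ such that, for every $N$, there is a set $Q_N$ of $n$ Taylor--Wiles places of level $N$, with a distinguished member $w_0$, for which
\begin{enumerate}
\item $H^2_c(\g_0)\to\bigoplus_{w\in Q_N}H^2(D_w,\g_0)$ is an isomorphism;
\item cup product and restriction to inertia at $w_0$ give a surjection
\[H^1_c(\g_0)\to\Hom(H^1_+,H^2_+)\oplus\Hom(H^1_-,H^2_-)\oplus k^4.\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $G_N\subset G_K$ be the common kernel of $\rb$, $\rb^c$, $\cb$ and $\eps\bmod p^N$. Let $\sigma$ be the product of $z$ with an element of $G'$ having order four under both $\rb$ and $\rb^c$. Frobenius elements in $G_N\sigma$ give Taylor--Wiles places of level $N$. Every nonzero $G_F$-submodule of $\g_0(1)$ has nonzero image in $\g_0/(\sigma-1)$, because its projection to $\ad\rb$ contains the scalars or $\ad^0\rb$.

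The group $H^1(G_K/G_N,\ad\rb(1))$ vanishes. This follows by inflation--restriction from $H^1(\SL_2(\F_q),\ad)=0$ \cite[Lemma 2.48]{DDT} and $\zeta_p\notin K$. So a nonzero class in $H^1(G_{F,S},\g_0(1))$ is nonzero on $G_N$, and hence at some Taylor--Wiles place. Choose $Q$, of bounded size, detecting all these classes. Since also $H^0(\g_0(1))=0$, Poitou--Tate duality gives (1) for $Q$ and all larger sets.

The cup product in (2) is dual to the cup product
\[\bigoplus_\pm H^1(G_{F,S},\g_{\pm1})\otimes H^1(G_{F,S},\g_{\mp1}(1))\longrightarrow H^2(G_{F,S\cup Q},\g_0(1)),\]
where the target is taken with compact support at $Q$. Let $\eta=\sum x_i\otimes y_i\ne0$ lie in the kernel. We show that one more place removes $\eta$ from the kernel.

There is a cochain $\nu$ with $d\nu=\sum[x_i,y_i]$ such that $\nu-\sum[u_{i,w},y_i]$ is a coboundary on $D_w$ for each $w\in Q$. Here $du_{i,w}=x_i|D_w$. This $\nu$ is unramified at $Q$, and by the choice of $Q$ it is unique up to a coboundary. By Chebotarev it therefore suffices to find $s\in G_N\sigma$ with
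\begin{equation}\label{detect}
\nu(s)-\sum[(s-1)^{-1}x_i(s),y_i(s)]\ne0\quad\text{in }\g_0/(\sigma-1).
\end{equation}
Multiply $s$ on the left by the commutator of $g,h\in G_N$. This leaves $x_i(s)$ and $y_i(s)$ unchanged, and changes $\nu(s)$ by
\[\pm B(g,h),\qquad B(g,h)=\sum\bigl([x_i(g),y_i(h)]-[x_i(h),y_i(g)]\bigr).\]
The values of $B$ span a $G_F$-submodule of $\g_0(1)$. So \eqref{detect} can be achieved once $B\neq0$.

The simple constituents $X$ of $\g_1,\g_{-1},\g_1(1),\g_{-1}(1)$ are pairwise non-isomorphic. One sees this from the action of $z$, their dimensions, their simplicity under $G'$, and $\zeta_p\notin K$. The element $z$ is central in $G_K/G_N$ and acts nontrivially on each $X$, so restriction to $G_N$ is injective on $H^1(X)$. Hence the evaluations at elements of $G_N$ span $\bigoplus_XH^1(X)^*\otimes X$ over $k$.

Extend $B$ bilinearly to this space. Choose $X\subset\g_{\pm1}$ and $Y\subset\g_{\mp1}(1)$ for which the component $\eta_{X,Y}$ is nonzero. On the corresponding summands,
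\[B(\lambda\otimes x,\lambda'\otimes y)=\eta_{X,Y}(\lambda,\lambda')[x,y].\]
Finally $[X,Y]\ne0$: the maps in $X$ have no common kernel, because $V_\mp$ is irreducible. So $B\ne0$.

Boundedly many such steps make the cup product surjective. Now add any further place $w_0$. By (1) and the Euler characteristic formula, $H^1_c(\g_0)$ gains four dimensions. They are detected by inertia at $w_0$, which gives (2).
\end{proof}

\subsection{The patched ring}

Fix a nonprincipal ultrafilter on the integers $N$. Let $R_\infty$ be the inverse limit over $i$ of the ultraproducts of the rings $R^\square_{Q_N}/\m^i$. It is graded, and carries a representation $V$ of the ultrapower $G_K^*$. Put
\[\delta=8|S|+2d+2e+4n.\]

\begin{prop}\label{structure}
Let $\q$ be a prime of $R^p$.
\begin{enumerate}
\item The scheme $Z(\q)=\Spec R_{\infty,0}/\q$ is irreducible, and its generic point lies over $\q$. If $\q$ is minimal, it has dimension $\delta$.
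\item If $\q$ is minimal, there is a point $\p\in Z(\q)$, with residue field $\kappa$ of characteristic zero, at which the completed local ring of $R_{\infty,0}$ is
\[A=\kappa[[b_ib'_j:1\le i,j\le e]].\]
The graded algebra $\cA=\bigoplus_jR_{\infty,j}\otimes A$ is $\kappa[b,b']\otimes_{\kappa[b_ib'_j]}A$, with $b_i$ of weight $1$ and $b'_j$ of weight $-1$. The four eigenvalues of a generator of inertia at $w_0$ are multiplicatively independent in $\kappa$.
\end{enumerate}
\end{prop}

\begin{proof}
First omit the data and conditions at $p$, and present the framed ring over $\hat\bigotimes_{v\in S}R_v$. The relative tangent and obstruction spaces are $H^1_c(\g)$ and $H^2_c(\g)$. Modulo $\m^N$, lifts at places of $Q_N$ are unobstructed. By Lemma~\ref{TW}(1), the limit therefore has a homogeneous presentation with no relations of weight zero, and with relations $f_\pm$ of weight $\pm1$ valued in $H^2_\pm$.

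The Euler characteristic formula gives $4n-4d$ variables of weight zero. In each weight $\pm1$ there are $d$ fewer variables than relations. For $t\in H^1_c(\g_0)$ and $x\in H^1_\pm$, the mixed second derivative of $f_\pm$ at $(t,x)$ is $[t,x]$, up to sign. This is the obstruction to lifting from $k[\varepsilon_1,\varepsilon_2]/(\varepsilon_1,\varepsilon_2)^2$ to $k[\varepsilon_1,\varepsilon_2]/(\varepsilon_1^2,\varepsilon_2^2)$.

Now let $\Fl\to\Spec R_\infty$ be the scheme of flags. It is projective and surjective, and is an isomorphism where the graded pieces have no common constituent. A residual flag at $v$ is a choice of an $\alpha_1$-line in $V_+$ and a $\beta_1$-line in $V_-$. So the closed fibre is geometrically connected. Let $\OO_y$ be the completed local ring of $\Fl$ at a closed point $y$. It is obtained from the presentation above by replacing each $R_v$, $v\mid p$, with the ring of local lifts with a flag lifting $y$.

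This local ring has no relations of nonzero weight. Summed over $v\mid p$, it has $d+e$ variables in each weight $\pm1$. Setting these to zero leaves a product of two rings of flagged lifts for $\GL_2$, for which the variables outnumber the relations by $8+6[F_v:\Q_p]$.

Our condition on roots of unity makes the diagonal characters unobstructed. So each of the two factors has at most one relation, and has one only if the residual ratio is cyclotomic. If the relation has a linear term, eliminate a variable. If not, its quadratic term vanishes on the variations of the extension class, and pairs them with the variations of the ratio by local duality. The latter form a space of dimension $[F_v:\Q_p]+1$, so the quadratic term has rank at least four.

Next use the linear terms of $f_\pm$ to eliminate variables. In weight $\pm1$ there remain $r_\pm$ relations, valued in a quotient of $H^2_\pm$, and $r_\pm+e$ variables, the coordinates on a subspace of $H^1_\pm$. Modulo $\m_{R^p}$, the leading forms of all the relations of $\OO_y$ are now
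\begin{equation}\label{cone}
M_+b,\qquad M_-b',\qquad q_i(x_i)+h_i(b,b').
\end{equation}
Here the $q_i$ are nondegenerate quadratic forms in disjoint sets $x_i$ of at least four local variables. By Lemma~\ref{TW}(2), the entries of the $r_\pm\times(r_\pm+e)$ matrices $M_\pm$, the four inertial coordinates at $w_0$, and the $x_i$ are independent coordinates of weight zero.

The variety $M_+b=0$ is a complete intersection, smooth wherever $b\neq0$ or $M_+$ is surjective. So it is normal, and so is $M_-b'=0$. Each remaining equation defines a flat family of normal quadrics over their product. Thus \eqref{cone} is a regular sequence defining a geometrically normal cone. It follows that $\OO_y$ is flat over $R^p$, with geometrically normal closed fibre of dimension $8|S_p|+2d+2e+4n$.

By Nishimura's theorem \cite[Proposition 2.4]{Nis}, a flat local map from a complete local ring whose closed fibre is geometrically normal has all its fibres geometrically normal. So the base change of $\Fl$ to the normalization of $R^p/\q$ is normal. It is connected, hence irreducible. Therefore $\Spec R_\infty/\q$ and $Z(\q)$ are irreducible, with generic points over $\q$.

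Take $y$ rational over $k$. The same argument shows that $\q$ and the variables of nonzero weight generate a prime $\mathfrak P$ of $\OO_y$, of height $2e$ over $\q\OO_y$. The following are nonzero modulo $\mathfrak P$, since they are already nonzero modulo $\mathfrak P+\m_{R^p}\OO_y$:
\begin{itemize}
\item a maximal minor of each matrix of relations of weight $\pm1$;
\item the differences of the four diagonal characters at each $v\mid p$;
\item $u-1$, for each nontrivial monomial $u$ in the inertial eigenvalues at $w_0$.
\end{itemize}
So $\OO_y/\q$ is regular at $\mathfrak P$, with $e$ parameters of each weight $\pm1$, and $\Fl\to\Spec R_\infty$ is an isomorphism near the image of $\mathfrak P$. There the flag of a block diagonal lift is fixed by $\mathbb G_m$, so the inverse image of $\mathfrak P$ in $R_\infty$ generates $\mathfrak P$ locally. Hence $R_\infty/\q$ has the same description at that prime. Let $\p$ be its part of weight zero.

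Both weights occur, so taking weight zero lowers dimensions by one. This proves (1), and shows that $\dim A=2e-1$ when $\q$ is minimal. As $R^p$ is reduced, $A$ is then a quotient of the domain $\kappa[[b_ib'_j]]$, which has the same dimension. So they are equal. Each $\cA_j$ is a generically nonzero quotient of the torsion-free module of rank one asserted in (2), and so equals it.
\end{proof}

Let $\Delta_Q$ be the $p$-part of $\prod_{w\in Q}(k_w^\times)^4$. Suppose we have a power series ring $\Lambda$ in $2d+2e$ variables over $\OO$, mapping compatibly to the rings $R_{Q,0}$. Suppose also that we have $R_{Q_N,0}$-modules $H_{Q_N}$, free of fixed nonzero rank over $\Lambda[\Delta_{Q_N}]$. After adding framing variables, they patch to an $R_{\infty,0}$-module $M$ which is finite free over a power series ring of dimension $\delta$. Thus $M$ is maximal Cohen--Macaulay, and its support is a union of components $Z(\q)$.

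In type B we take $\Lambda$ to be the ring parametrizing the restrictions of the $\chi_i$ to inertia. The ring $R_{\emptyset,0}$ is a quotient of $R_{\infty,0}$ by $8|S|-1+4n$ elements, so
\begin{equation}\label{lower}
\dim R_{\emptyset,0}\ge\dim\Lambda.
\end{equation}

\section{Modularity}

The following statement replaces cyclic descent. Its proof occupies \S\S\ref{prep}--\ref{bianchi}.

\begin{thm}\label{descent}
Let $p$ be odd, and let $K$ be a CM field in which every $p$-adic place of the real subfield $F$ splits. Let $\rb:G_K\to\GL_2(\bar\F_p)$ be big, and reducible at each place above $p$. Suppose that, for a solvable CM extension $L$ with $\zeta_p\notin L$, the restriction $\rb|G_L$ comes from an ordinary cuspidal representation $\pi$ of weight zero. Then $\rb$ is modular.
\end{thm}

Write $\Sh$ for a Shimura variety of the quasi-split group $U(2,2)$, and $D$ for its dimension. Besides Hida's control theorem and independence of weight (\cite{Ger}, \cite[\S5.2]{ACC}), we use the following.
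\begin{itemize}
\item[(A)] Eigenclasses in $H^*(X_U,\bar\F_p)$ have Galois representations \cite{Sch}.
\item[(B)] Cohomological discrete representations of the unitary groups below have base changes to $\GL_4$. Conversely, regular algebraic conjugate self-dual cuspidal representations $\Pi$ descend to them \cite{Lab,Mok}. The Galois representation of such a $\Pi$ is pure, has a symmetric pairing, satisfies local-global compatibility everywhere, and is ordinary if $\Pi$ is (\cite[\S2.1]{BLGGT}, \cite{Car}).
\item[(C)] At a decomposed generic maximal ideal, the mod $p$ cohomology of $\Sh$ vanishes below degree $D$, and that with compact support vanishes above degree $D$ \cite{CS,Kos}.
\end{itemize}

\subsection{Preparations}\label{prep}

Let $S_0$ be a finite set of rational primes containing $p$ and those where $K$, $\rb$ or $\pi$ ramifies. Enlarge $L$, keeping $\zeta_p\notin L$, so that the following hold.
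\begin{itemize}
\item The real subfield $L^+$ has degree $d'\geq2$, and $L$ contains an imaginary quadratic field in which $S_0$ splits. In particular $L/L^+$ is unramified at all finite places.
\item Above $S_0$, the representations $\rb$ and $\eps\bmod p^2$ are locally trivial and $\pi$ has Iwahori-fixed vectors. The ordinary characters of $\pi$ have trivial reduction.
\item Above $S_0\setminus\{p\}$, every local lift of $\rb$ over $K$, with values in a domain, is unipotent on the inertia groups of $L$.
\end{itemize}

Choose a large prime $m$. By Chebotarev and Kummer theory there is a prime $t\notin S_0$, totally split in the field obtained from $L(\zeta_{mp^2})$ by splitting $\rb$, modulo which no member of $S_0$ is an $m$th power. Let $\cb$ be a Dirichlet character of conductor $t$ and order $m$, and let $\chi$ be its Teichm\"uller lift. Make one more extension of $L$, split above $S_0$ and of $p$-power local degree above $t$, so that the last condition also holds above $t$.

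Let $S$ consist of the places above $S_0\cup\{t\}$. Then \S\ref{def} applies over both $K$ and $L$. Multiplying the element used in the Notation section by an element like $z$ shows that $\bar V$ is decomposed generic over both fields.

Conjugate duality exchanges $V_+$ and $V_-$, and these are not cyclotomic twists of one another. So any discrete cohomological representation of a unitary group with residual representation $\bar V$ has cuspidal base change.

\subsection{A cusp form over $L$}

\begin{lem}\label{formL}
There is an ordinary $\Pi$ as in (B) on $\GL_4/L$, unramified outside $S$ and lifting $\bar V|G_L$, whose ordinary characters at each $\tilde v$ reduce to $\alpha_1,\beta_1,\beta_2,\alpha_2$.
\end{lem}

\begin{proof}
Let $U$ be pro-$p$ Iwahori above $p$, a deep principal congruence subgroup at the other places of $S$, and maximal elsewhere. Throughout we take ordinary parts and localize at the maximal ideal of $\pi\otimes\chi$.

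We use \cite[Theorem 5.4.3]{ACC}. Let $\lambda$ be a dominant weight of $U(2,2)$, and let $w=(w_v)_{v\mid p}$ be a Kostant representative for the Siegel parabolic. Then a non-Eisenstein ordinary eigensystem in $H^{i-\ell(w)}(X_U,\mathcal V_{w\cdot\lambda})$ transfers to an ordinary eigensystem in $H^i(\partial\Sh,\mathcal V_\lambda)$. The coefficients are $\OO$-lattices, and $\ell(w)=\sum[L_v^+:\Q_p]\ell(w_v)$. The ordinary characters of the transfer are a shuffle of those of $V_+$ and $V_-$. The two elements $w_v$ of length two give the shuffles $+--\,+$ and $-++\,-$.

Choose $w$ giving the first shuffle, so that $\ell(w)=2d'$. Choose a parallel $\lambda$ with $w\cdot\lambda\equiv0$ modulo $|k^\times|$, for which the six positive differences of Hodge--Tate weights are distinct. We claim that $H^{2d'}(X_U,\mathcal V_{w\cdot\lambda})\ne0$.

Choose a primitive element $\gamma$ of the free abelian group $\OO_L^\times\cap\det U$. Pulling back by the determinant gives a class $\xi\in H^1(X_U,\Z)$ with $\xi(\gamma)=1$ on every component. The central flow by $|\gamma|^s$ is a circle action on $X_U$; let $\iota$ be contraction along it. Both $\iota$ and cup product with $\xi$ commute with Hecke operators, and $\iota\xi+\xi\iota=2$.

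So $\iota\xi/2$ is an idempotent on $H^{2d'-1}(X_U,\OO)$. It is nonzero, because the cohomology of $\pi$ is the tensor product of an exterior algebra containing $\xi$ with a space which is nonzero in all degrees from $d'$ to $2d'$. Hence $\xi$ acts nontrivially on $H^{2d'-1}(X_U,k)$. By independence of weight, it acts nontrivially on $H^{2d'-1}(X_U,\mathcal V_{w\cdot\lambda}/\varpi)$. If the claim failed, every class in this last group would lift to an integral class, and would be killed by $\xi$. This proves the claim.

By (C), the group $H^{4d'}(\Sh,\mathcal V_\lambda)$ is torsion-free and surjects onto the boundary cohomology. Our condition on differences makes $\lambda$ ``CTG'' in the sense of \cite{ACC}, so this group is cuspidal after inverting $p$ \cite[Theorem 2.4.11]{ACC}. Now apply (B).
\end{proof}

\subsection{A cusp form over $K$}

\begin{lem}\label{formK}
The conclusion of Lemma~\ref{formL} holds over $K$.
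\end{lem}

\begin{proof}
We first work in type B, on a definite unitary group over $L^+$ which is quasi-split at all finite places. Let $S_1$ be the set of places of $L^+$ above $S\setminus S_p$.

Add to $S$ a split place $u$ of large residue characteristic, at whose Frobenius $\bar\eps$ and $\cb$ are nontrivial and $\rb,\rb^c$ have eigenvalue ratios outside $\F_p$. The ring $R_u$ is formally smooth, and pro-unipotent Iwahori level at $u$ makes the level neat.

At $v\in S_1$ we use Iwahori level with character $\vartheta\psi$. Here $\vartheta$ corresponds to $(\chi,\chi,\chi^{-1},\chi^{-1})$ on inertia, and $\psi$ has $p$-power order. Hida theory gives modules $H^\psi_Q$ over $R_{Q,0}$, free over $\Lambda[\Delta_Q]$, with coinvariants $H^\psi_\emptyset$. Modulo $\varpi$ they do not depend on $\psi$. The form of Lemma~\ref{formL} contributes for some $\psi$, since at $v\in S_1$ its semisimplified parameter is a sum of tame characters. So all these modules are nonzero.

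Now use Taylor's argument \cite[Proposition 3.1 and \S4]{Tay08}. Take $\psi$ with distinct entries at each $v\in S_1$. The support of the patched module $M^\psi$ contains some $Z(\q)$, where $\q$ is minimal and inertia has two distinct prescribed characters on each block. By Taylor's proposition, the locus in $\Spec R^p$ with these characters is irreducible. It has the same special fibre as the locus $\Spec R^1$ on which inertia has eigenvalues $\vartheta$. Moreover each generic point of that special fibre lies on a unique component of $\Spec R^1$, and all these components have full dimension.

Since $M^1/\varpi\cong M^\psi/\varpi$, Proposition~\ref{structure}(1) shows that $M^1$ is supported on all of $\Spec(R_{\infty,0}\otimes_{R^p}R^1)$. Hence $R_{\emptyset,0}\otimes_{R^p}R^1$, computed with any choice of framings, is finite over $\Lambda_L$, and its points of dominant weight are automorphic.

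Write $R^K$ for the ring $R_{\emptyset,0}$ over $K$, normalized with the same $g_0,g_1\in G_L$. Restriction to $G_L$ maps $\Spec R^K$ into the locus just described. This map is finite: on its closed fibre the eigenvalues of all $V(g)$ and the values of the $\chi_i$ are roots of unity. So $R^K$ is finite over $\Lambda_K$. By \eqref{lower}, it has a point above every point of $\Spec\Lambda_K$.

Choose one with parallel Hodge--Tate weights $h_1<\dots<h_4$, having gaps at least two and $h_1+h_4\ne h_2+h_3$. Let $V$ be the associated semisimple representation. Then $V|G_L$ comes from a cuspidal representation, so it is pure of weight $3$. It is irreducible, for otherwise its constituent lifting $V_+$ would have determinant of weight $6+h_1+h_4-h_2-h_3\neq6$. By solvable descent \cite[Lemma 1.4]{BLGHT}, $V$ is automorphic over $K$. The gaps force the monodromy at $p$ to vanish. So local-global compatibility shows that the form is ordinary, with characters $\chi_i$.
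\end{proof}

\subsection{The Galois action}

\emph{From now on suppose that $\rb$ is not modular.} We work over $K$, and localize the cohomology of $\Sh$ at the maximal ideal of $\bar V$.

The boundary cohomology then vanishes at every level. A contribution from the Siegel parabolic would, by (A), make $V_+$ or $V_-$ modular. A contribution from another parabolic would give a character of $G_K$ whose value at each $g$ is an eigenvalue of $\bar V(g)$. This fails for an element of $G'$ having order four in both blocks. So, by (C), the cohomology is concentrated in degree $4d$, is torsion-free, and is interior.

Hida theory and (B) now give modules $H_Q$ of type B, dual to ordinary cohomology and free over $\Lambda[\Delta_Q]$. They are nonzero by Lemma~\ref{formK}, provided that the fixed level at $S\setminus S_p$ is deep enough.

These modules carry a commuting action of an open normal subgroup $\Gamma\subset G_\Q$, contained in $G_K$. The Eichler--Shimura relation \cite{Wed,Wu} says that Frobenius at a totally split prime of good reduction satisfies the Hecke polynomial. We apply it to the product of $\Sh$ with a zero-dimensional Shimura variety, which is of PEL type \cite{RSZ}. After a Tate twist, Chebotarev gives the following, for a suitable CM type $\Phi$:
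\begin{equation}\label{ES}
\text{each }\gamma\in\Gamma\text{ satisfies on }H_Q\text{ its characteristic polynomial on }W=\bigotimes_{\tau\in\Phi}{\textstyle\bigwedge^2}V^\tau.
\end{equation}
This relation passes to the action of the ultrapower $\Gamma^*$ on the patched module $M$.

Choose a component $Z(\q)$ in the support of $M$, and take $A$ and $\cA$ from Proposition~\ref{structure}. Then $N=M\otimes A$ is a nonzero maximal Cohen--Macaulay $A$-module. Let $\mathcal U$ be the punctured spectrum of $A$. The modules $\cA_j$ define line bundles $\OO(j)$ on $\mathcal U$. The next two lemmas apply to either type.

\begin{lem}\label{galois}
Suppose that $e\ge2$ and that \eqref{ES} holds. Then $N$ has direct summands $N_j$ for $-d\le j\le d$, and there is a nonzero coherent sheaf $\cN$ on $\mathcal U$ with $N_j=H^0(\mathcal U,\cN(j))$. The construction is functorial for $\Gamma^*$-equivariant maps.
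\end{lem}

\begin{proof}
Let $x$ be a point of $\Spec\cA$ above $\mathcal U$. We first show that $\Gamma^*$ has Zariski dense image in $G=\prod_{\tau\in\Phi}\GL_4$ at $x$.

The algebra spanned by $V(G_K^*)$ contains both diagonal blocks, and has nonzero entries at $x$ in both other blocks. So $V_x$ is absolutely irreducible. The Zariski closure of its image contains a maximal torus, generated by inertia at $w_0$. It is therefore either $\GL_4$, or permutes transitively the summands of a nontrivial decomposition. In the second case the trace vanishes on a coset of a normal subgroup with quotient in $S_4$. The trace of $\bar V$ then vanishes there too. This is impossible, since $V_+$ and $V_-$ remain absolutely irreducible and non-isomorphic on such a subgroup.

So each projection of the closure of $\Gamma^*$ is $\GL_4$. As $w_0$ has degree one, and is the only place of $S\cup Q_N$ with its residue characteristic, the conjugates of its inertia group give a maximal torus in each factor separately. A normal subgroup of $\GL_4$ containing a maximal torus is everything. This proves density.

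Next take $x$ generic, and let $\mathcal G$ be the Zariski closure of $\Gamma^*$ in $G\times\GL(N_x)$. The relation \eqref{ES} holds on $\mathcal G$. So the kernel $\mathcal K$ of $\mathcal G\to G$ is unipotent, and $\mathcal G=G\ltimes\mathcal K$. The weights of $G$ on $N_x$ are weights of the minuscule representation $W$, so $N_x$ is $W$-isotypic under $G$.

The weights of $\mathrm{Lie}\,\mathcal K\subset\End N_x$ thus lie in the root lattice. If $\mathcal K\ne1$, there is a nonzero $X\in\mathrm{Lie}\,\mathcal K$ of weight zero. For general $s$ in the maximal torus, $s\exp X$ is then not semisimple, yet satisfies a separable polynomial. Hence $\mathcal K=1$. As $N$ is torsion-free, $A[\Gamma^*]$ acts on $N$ through its image $\mathcal E$ in $\End W$.

The standard basis vectors $\nu$ of $W$ have $\mathbb G_m$-weights $j(\nu)$, which take every value from $-d$ to $d$. The algebra $\mathcal E$ lies in the algebra $\mathcal E'$ of matrices with $(\nu,\nu')$ entry in $\cA_{j(\nu)-j(\nu')}$. By density, Burnside's theorem and Nakayama's lemma, $\mathcal E=\mathcal E'$ over $\mathcal U$. Since $N$ has depth at least two, it equals its module of sections over $\mathcal U$. So $\mathcal E'$ acts on $N$.

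Let $N_j$ be the image of the diagonal idempotent at some $\nu$ with $j(\nu)=j$. The off-diagonal entries of $\mathcal E'$ give maps $\cA_j\otimes N_0\to N_j$, which are isomorphisms over $\mathcal U$. Take $\cN$ to be the sheaf defined by $N_0$.
\end{proof}

\begin{lem}\label{koszul}
Let $e\ge2$, and let $\cN$ be a nonzero coherent sheaf on $\mathcal U$. Then $N_j=H^0(\mathcal U,\cN(j))$ cannot be maximal Cohen--Macaulay for $2e$ consecutive values of $j$.
\end{lem}

\begin{proof}
Suppose it is, for $-e\le j\le e-1$. Since $\dim A=2e-1$, for these $j$ we have $H^i(\mathcal U,\cN(j))=0$ when $1\le i\le 2e-3$. This range includes $1\le i\le e-1$.

The $b_i$ generate $\OO(1)$, so their Koszul complex
\[0\to\cN(-e)\to\cdots\to\cN(-1)^e\to\cN\to0\]
is exact. The vanishing gives $N_0=\sum b_iN_{-1}$. Likewise the Koszul complex of the $b'_j$,
\[0\to\cN(e-1)\to\cdots\to\cN^e\to\cN(-1)\to0,\]
gives $N_{-1}=\sum b'_jN_0$. Hence $N_0=\m_AN_0$, and $N_0=0$, a contradiction.
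\end{proof}

If $d\ge2$, then $e=d$ and Lemma~\ref{galois} supplies $2d+1$ consecutive twists. This contradiction proves Theorem~\ref{descent} when $F\ne\Q$.

\subsection{Imaginary quadratic fields}\label{bianchi}

Let $F=\Q$. We construct two modules of type P. Each supplies three consecutive twists, and together they supply four.

Let $P\subset\GL_4(\Q_p)$ be the parabolic with Levi subgroup $G_1\times G_2$, where $G_i=\GL_2(\Q_p)$. Let $\Omega$ be the $P$-ordinary part of $\varinjlim_{U_p}H^4(\Sh_{U^pU_p},\OO[1/p]/\OO)$, with the same tame level and tame localization as for $H_Q$. Because the cohomology lies in one degree, $\Omega$ is admissible and injective over $\GL_2(\Z_p)^2$. Its invariants under congruence subgroups are $P$-ordinary cohomology groups of finite level (compare \cite[\S4]{BD}). The same holds for the smaller standard parabolics.

Replace $\Omega$ by its summand in the blocks of $G_1$ and $G_2$ attached to $\alpha_1+\beta_1$ and $\beta_2+\alpha_2$. Because of $\cb$, the ratios of these characters differ from $1$ and $\bar\eps^{\pm1}$. We use the following description of such a block (\cite[\S\S7--8]{Pas}; see \cite{PT} for small $p$). It is stated there with fixed central character, and the general case follows by twisting, as $p$ is odd.
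\begin{itemize}
\item There are two irreducible objects, both principal series, with injective envelopes $J,J'$. Objects involving only one of them are parabolically induced.
\item The centre is the pseudodeformation ring $R^{\rm ps}$, and its reducibility ideal is principal, say $(s)$.
\item The modules $\Hom(J,J')$ and $\Hom(J',J)$ are generated by surjections with parabolically induced kernels, whose composites are $s$.
\end{itemize}

Let $\Sigma$ be an object of the block which is injective over $\GL_2(\Z_p)$. It has no coinvariants under the unipotent subgroup, so $\Hom(\Sigma,J)\to\Hom(\Sigma,J')$ is injective. Let $\Sigma'$ be the largest subobject involving only the socle of $J'$. Then $\Sigma/\Sigma'$ embeds in a sum of copies of $J$, so the cokernel is $\Hom(\Sigma',J')$. This is the dual of one of the two summands of the ordinary part of $\Sigma$, with $R^{\rm ps}/s$ acting through the torus. Exchanging $J$ and $J'$ gives the other summand.

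Apply $\Hom(-,J)$ or $\Hom(-,J')$ to $\Omega$ in the factor $G_1$, dualize, and apply $\Hom(-,J)$ in the factor $G_2$. Call the results $H_Q$ and $H'_Q$. They are modules over $R^{\rm ps}_1\hat\otimes R^{\rm ps}_2$, with $\Gamma$-equivariant maps
\[\phi:H_Q\to H_Q',\qquad\phi':H'_Q\to H_Q,\]
whose composites are $s_1$.

By the preceding paragraph, used twice, $(s_1,s_2)$ is a regular sequence on each module. The quotient is filtered by the Borel-ordinary modules for four orderings of the characters. Each of these is finite free over $\Lambda[\Delta_Q]$, where $\Lambda$ is the ring of type B, and one is the nonzero module of type B. Lift $\Lambda$ to $R^{\rm ps}_1\hat\otimes R^{\rm ps}_2$. Then $H_Q$ and $H_Q'$ are free of fixed nonzero rank over $\Lambda[[s_1,s_2]][\Delta_Q]$.

\begin{lem}
The Hecke operators and the two centres define an action on $\Omega$ of the ring $R_{Q,0}$ of type P, and \eqref{ES} holds. On each summand of the ordinary part for $G_1$, the action factors through the local condition that the plane has a stable line of the corresponding residual character, $\alpha_1$ or $\beta_1$.
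\end{lem}

\begin{proof}
We reduce to principal series, by the density argument of \cite{EP}. Map $1+p^rM_2(\Z_p)$ onto $C=\Z/p^r$ by $1+p^rX\mapsto X_{11}$. In $\OO[C]$, the norm element is congruent modulo $p^r$ to an element of augmentation zero. By injectivity, every vector of $\Omega$ therefore comes from a sum of classical $P$-ordinary classes which transform, in both factors, by nontrivial characters of $C$ for some $r$. So it suffices to check relations on those classes.

Such a character contains a split fundamental stratum. Hence a Hecke eigenclass of this kind generates a multiple of $\pi_1\otimes\pi_2$, where each $\pi_i$ is a principal series with ramified ratio of characters.

By $P$-ordinarity, the two Frobenius slopes belonging to $\pi_1$ have sum $1$. The Newton and Hodge polygons of $V|D_{\tilde v}$ thus meet in the middle. This gives a stable plane $V_1$ of weights $0,1$, with quotient $V_2$ of weights $2,3$. The semisimplification of $V_i$ is determined by $\pi_i$. With the usual cyclotomic normalization, $R_i^{\rm ps}$ acts on the universal unitary completion of $\pi_i$ through $\Tr V_i$ \cite{BB,BE,Pas}. So on this class the Hecke operators and the centres act through a point of $R_{Q,0}$.

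Since traces and the $T_i$ generate $R_{Q,0}$, this gives the action and \eqref{ES}. The same argument for the parabolic of type $(1,1,2)$ gives the last assertion.
\end{proof}

Patch both modules with the same ultrafilter. They have the same support. Localizing as before, now with $e=2$, gives maximal Cohen--Macaulay $A$-modules $N$ and $N'$.

Over $\cA$ the stable plane is unique. The residual Ext groups between $\alpha_1$ and $\beta_1$ are one-dimensional. So the two off-diagonal entries of the action on the plane are multiples of single elements $b\in\cA_1$ and $b'\in\cA_{-1}$, which they generate, and $(bb')=(s_1)\neq0$. The ideals $\mathcal I=b\cA_{-1}$ and $\mathcal I'=b'\cA_1$ are invertible on $\mathcal U$, with product $(s_1)$.

By the lemma, one of these ideals kills the cokernel of $\phi$, and the other kills that of $\phi'$. Say that $\mathcal IN'\subset\phi N$ and $\mathcal I'N\subset\phi'N'$; the other case is symmetric. Applying $\phi$ to the second inclusion gives $\mathcal I'\phi N\subset s_1N'$. So $\phi N=\mathcal IN'$ over $\mathcal U$.

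Now $\mathcal I\cong\OO(-1)$, so the sheaves of Lemma~\ref{galois} satisfy $\cN\cong\cN'(-1)$. Therefore $H^0(\mathcal U,\cN'(j))$ is maximal Cohen--Macaulay for $j=-2,-1,0,1$. This contradicts Lemma~\ref{koszul}, and completes the proof of Theorem~\ref{descent}. \qed

\subsection{The main theorem}

\begin{proof}[Proof of the theorem]
The field $\tilde K$ is CM, so complex conjugation is central in its Galois group. It therefore does not contain the given $S_6$-extension of $F$. As $A_6$ is simple, $\rb|G_{\tilde K}$ still has projective image $\PSL_2(\F_9)$. So $\rb$ is big. Corollary~\ref{overL} supplies the remaining hypothesis of Theorem~\ref{descent} with $p=3$.
\end{proof}

\begin{proof}[Proof of the corollary]
The prime $3$ is unramified in $N$ and splits in $K=\Q(\sqrt\Delta)$. In particular $\zeta_3\notin K$, and $\zeta_5\notin K$ because $K$ is quadratic. By Tate's theorem, $G_K\to A_6\cong\PSL_2(\F_9)$ lifts to a representation $\rb$ in $\GL_2(\bar\F_3)$. Above $3$ its projective image is cyclic, so it is reducible there. There is only one real place, so the theorem applies.
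\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ACC} P. Allen, F. Calegari, A. Caraiani, T. Gee, D. Helm, B. Le Hung, J. Newton, P. Scholze, R. Taylor, J. Thorne, Potential automorphy over CM fields, \emph{Ann. of Math.} 197 (2023).
\bibitem{AKT1} P. Allen, C. Khare, J. Thorne, Modularity of $\PGL_2(\F_p)$-representations over totally real fields, arXiv:2104.14732.
\bibitem{AKT2} P. Allen, C. Khare, J. Thorne, Modularity of $\GL_2(\F_p)$-representations over CM fields, arXiv:1910.12986.
\bibitem{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, Potential automorphy and change of weight, \emph{Ann. of Math.} 179 (2014).
\bibitem{BLGHT} T. Barnet-Lamb, D. Geraghty, M. Harris, R. Taylor, A family of Calabi--Yau varieties and potential automorphy II, \emph{Publ. RIMS} 47 (2011).
\bibitem{BC} J. Bella\"iche, G. Chenevier, Families of Galois representations and Selmer groups, \emph{Ast\'erisque} 324 (2009).
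\bibitem{BB} L. Berger, C. Breuil, Sur quelques repr\'esentations potentiellement cristallines de $\GL_2(\Q_p)$, \emph{Ast\'erisque} 330 (2010).
\bibitem{BD} C. Breuil, Y. Ding, Higher $\mathcal L$-invariants for $\GL_3(\Q_p)$ and local-global compatibility, \emph{Camb. J. Math.} 8 (2020).
\bibitem{BE} C. Breuil, M. Emerton, Repr\'esentations $p$-adiques ordinaires de $\GL_2(\Q_p)$ et compatibilit\'e local-global, \emph{Ast\'erisque} 331 (2010).
\bibitem{Car} A. Caraiani, Monodromy and local-global compatibility for $l=p$, \emph{Algebra Number Theory} 8 (2014).
\bibitem{CN} A. Caraiani, J. Newton, On the modularity of elliptic curves over imaginary quadratic fields, arXiv:2301.10509.
\bibitem{CS} A. Caraiani, P. Scholze, On the generic part of the cohomology of non-compact unitary Shimura varieties, \emph{Ann. of Math.} 199 (2024).
\bibitem{CHT} L. Clozel, M. Harris, R. Taylor, Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations, \emph{Publ. Math. IH\'ES} 108 (2008).
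\bibitem{DDT} H. Darmon, F. Diamond, R. Taylor, Fermat's Last Theorem, in \emph{Elliptic curves, modular forms and Fermat's Last Theorem}, International Press, 1997.
\bibitem{DT} A. Dotto, J. Thorne, On the modularity of residually reducible Galois representations of rank 2, arXiv:2610.41764.
\bibitem{Eke} T. Ekedahl, An effective version of Hilbert's irreducibility theorem, \emph{S\'em. Th\'eorie des Nombres, Paris 1988--89}.
\bibitem{Ell} J. Ellenberg, Serre's conjecture over $\F_9$, \emph{Ann. of Math.} 161 (2005); arXiv:math/0107147.
\bibitem{EP} M. Emerton, V. Pa\v sk\=unas, On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras, \emph{J. \'Ec. polytech. Math.} 7 (2020).
\bibitem{vdG} G. van der Geer, \emph{Hilbert modular surfaces}, Springer, 1988.
\bibitem{Ger} D. Geraghty, Modularity lifting theorems for ordinary Galois representations, \emph{Math. Ann.} 373 (2019).
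\bibitem{KW} C. Khare, J.-P. Wintenberger, Serre's modularity conjecture I, II, \emph{Invent. Math.} 178 (2009).
\bibitem{Kos} T. Koshikawa, On the generic part of the cohomology of local and global Shimura varieties, arXiv:2106.10602.
\bibitem{Lab} J.-P. Labesse, Changement de base CM et s\'eries discr\`etes, in \emph{On the stabilization of the trace formula}, International Press, 2011.
\bibitem{Mok} C. P. Mok, Endoscopic classification of representations of quasi-split unitary groups, \emph{Mem. AMS} 235 (2015).
\bibitem{Nek} J. Nekov\'a\v r, Eichler--Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties, \emph{Ann. Sci. ENS} 51 (2018).
\bibitem{Nis} J. Nishimura, On ideal-adic completion of noetherian rings, \emph{J. Math. Kyoto Univ.} 21 (1981).
\bibitem{Pas} V. Pa\v sk\=unas, The image of Colmez's Montreal functor, \emph{Publ. Math. IH\'ES} 118 (2013).
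\bibitem{PT} V. Pa\v sk\=unas, S.-N. Tung, Finiteness properties of the category of mod $p$ representations of $\GL_2(\Q_p)$, \emph{Forum Math. Sigma} 9 (2021).
\bibitem{RSZ} M. Rapoport, B. Smithling, W. Zhang, On Shimura varieties for unitary groups, \emph{Pure Appl. Math. Q.} 17 (2021).
\bibitem{Sch} P. Scholze, On torsion in the cohomology of locally symmetric varieties, \emph{Ann. of Math.} 182 (2015).
\bibitem{Sho} J. Shotton, The Breuil--M\'ezard conjecture when $l\ne p$, \emph{Duke Math. J.} 167 (2018).
\bibitem{Sta} R. Stanley, Linear Diophantine equations and local cohomology, \emph{Invent. Math.} 68 (1982).
\bibitem{Tay03} R. Taylor, On icosahedral Artin representations II, \emph{Amer. J. Math.} 125 (2003).
\bibitem{Tay08} R. Taylor, Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations II, \emph{Publ. Math. IH\'ES} 108 (2008).
\bibitem{Var} I. Varma, Local-global compatibility for regular algebraic cuspidal automorphic representations when $\ell\ne p$, \emph{Forum Math. Sigma} 12 (2024).
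\bibitem{Wed} T. Wedhorn, Congruence relations on some Shimura varieties, \emph{J. Reine Angew. Math.} 524 (2000).
\bibitem{Wu} Z. Wu, $S=T$ for Shimura varieties and moduli spaces of $p$-adic shtukas, arXiv:2110.10350; see also arXiv:2203.09355.
\end{thebibliography}

\end{document}
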